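\documentclass[12pt]{amsart}

\usepackage{amssymb, amsfonts, amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{coro}[subsection]{Corollary}
\newtheorem{lemm}[subsection]{Lemma}
\newtheorem{defn}[subsection]{Definition}

\theoremstyle{definition}
\newtheorem{ques}[subsection]{Question}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cY}{\mathcal Y}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\lc}{\operatorname{lc}}
\newcommand{\CH}{\operatorname{CH}}

\title[$R$-equivalence on linear quotients]
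{$R$-equivalence on linear quotients over function fields of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}


\begin{abstract}
  Let $K$ be the function field of a complex surface which is not
  ruled. We construct a finite $p$-group $G$ such that a smooth
  projective model of $V/G$, where $V$ is a faithful linear
  representation of $G$, has uncountably many $R$-equivalence classes
  of $K$-points. Hence the finiteness of $R$-equivalence on linear
  groups over such fields extends neither to homogeneous spaces nor to
  unirational varieties defined over $\C$. The points which we separate
  are all rationally equivalent. The result holds for every
  non-uniruled variety of dimension at least two in place of the
  surface.
\end{abstract}

\maketitle

\tableofcontents

\setcounter{section}{1}
\section*{Introduction}

This article deals with the finiteness problem for $R$-equivalence over
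function fields of complex surfaces. If $X$ is a projective variety over
a field $K$, then $X(K)/R$ is the quotient of $X(K)$ by the equivalence
relation generated by $\varphi(0)\sim\varphi(1)$, where $\varphi$ runs
through the $K$-morphisms $\PP^1\to X$. In characteristic zero this set
is a birational invariant of smooth projective varieties
\cite[Proposition 10]{CS}. We are interested in models of $V/G$, where
$G$ is a finite group and $V$ is a faithful linear representation of
$G$. A general $K$-point of $V/G$ defines a $G$-Galois algebra over $K$,
and $R$-equivalence is related to the problem of joining two such
algebras by $G$-covers of the line (see \cite{CT1}, \cite{Gil},
\cite{MB}).

Koll\'ar proved that $X(K)/R$ is finite for smooth projective rationally
connected varieties over local fields of characteristic zero
\cite{Kol3}, and that it can be infinite over $\Q(t)$ \cite{Kol4}. The
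function field of a complex surface has cohomological dimension two, and
linear groups over it behave much as they do over a totally imaginary
number field. In particular, Colliot-Th\'el\`ene, Gille and Parimala
\cite{CGP} showed that over such a field $R$-equivalence is finite on
every connected linear group without factors of type $E_8$. For
homogeneous spaces with connected stabilizers, Colliot-Th\'el\`ene and
Kunyavski\u{\i} \cite{CK} described a finite quotient of $X(K)/R$. The
general problem, for which we refer to the survey \cite{CT3}, is the
following.
\begin{ques}\label{q1}
  Let $K$ be the function field of a complex surface and $X$ a smooth
  projective rationally connected $K$-variety. Is $X(K)/R$ finite?
\end{ques}
There are two natural cases in which a positive answer looks most
likely. One is suggested by the results just mentioned. In the other,
$X$ has good reduction at every place of $K$ over $\C$.
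\begin{ques}\label{q2}
  Is $X(K)/R$ finite if $X$ is a compactification of a homogeneous space
  of a connected linear group, or if $X$ is defined over $\C$?
\end{ques}
A compactification of $\GL_N/G$ satisfies both conditions. The usual
obstruction to $R$-equivalence on it is the unramified Brauer group
$B_0(G)$ of Saltman \cite{Sal} and Bogomolov \cite{Bog}, which was used
for this purpose in \cite{CT1}. It separates only finitely many classes,
since both $B_0(G)$ and the $|G|$-torsion of the unramified Brauer group
of $K$ are finite.

We show that the answer to both questions is negative. Let $Y$ be a
non-uniruled complex variety of dimension at least two and $K=\C(Y)$.
For almost all primes $p$ we construct a $p$-group $G$ of class two such
that $X(K)/R$ has the cardinality of the continuum, where $X$ is a
smooth projective model of $V/G$ (Theorem~\ref{main}). The points which
we construct have the same class in $\CH_0(X_K)$, so unramified
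cohomology does not distinguish any two of them. By restriction of
scalars we also obtain a homogeneous space over $\C(x,y)$ with
uncountably many classes. We do not decide the case of connected
stabilizers, nor that of function fields of curves.

The obstruction comes from a valuation of $K$ with residue
characteristic $p$. It is the map from $K_2/p$ to logarithmic forms on
the residue field, that is, the first graded piece of the filtration of
Bloch and Kato \cite{BK}. Differential forms in characteristic $p$ were
introduced into rationality questions by Koll\'ar \cite{Kol1}, and
applied to the Noether problem in \cite{AV} and \cite{EV}. We also use
the idea that Steinberg relations determine the addition in a field. It
comes from the work of Bogomolov and Tschinkel \cite{BT} on the
reconstruction of function fields (see also \cite{Top}). We need a
version of it which involves finitely many relations and is valid in
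families, and we prove this version below.

\section{The group $G_\Sigma$}

Fix a prime $p$ and a primitive $p$-th root of unity in $\Qb\subset\C$.
For a field $L\supset\Qb$ we identify $H^1(L,\F_p)$ with $L^*/L^{*p}$.
Let $K\supset\C$ be a field and let $\Sigma\subset K\setminus\{0,1\}$ be
a finite set which is stable under $f\mapsto 1-f$. Denote by $E$ the
subgroup of $K^*/K^{*p}$ generated by $\Sigma$.

\begin{defn}
  A $\Sigma$-system over a field $L\supset\Qb$ is a homomorphism
  $a: E\to L^*/L^{*p}$ such that
  \[
  \{a(f),a(1-f)\}=0\quad\text{in } K_2(L)/p\quad\text{for all }f\in\Sigma.
  \]
\end{defn}

For example, the inclusion of $E$ is a $\Sigma$-system over $K$.

Let $A=\Hom(E,\F_p)$. We define $G=G_\Sigma$ to be the set
$A\times\F_p^{\Sigma}$ with the product
\[
(u,z)(u',z')=\bigl(u+u',\ z+z'+(u(f)\,u'(1-f))_{f\in\Sigma}\bigr).
\]
It is a central extension of $A$ by $\F_p^\Sigma$. Let $V$ be a faithful
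representation of $G$ over $\Qb$ and $U\subset V$ a nonempty invariant
open set on which $G$ acts freely. We may take $V$ to be the space of
$N\times N$ matrices and $U=\GL_N$, for an embedding $G\subset\GL_N$.
The fibre of $U\to U/G$ over $x\in (U/G)(L)$ is a $G$-torsor. The
induced $A$-torsor is given by a homomorphism
\[
a_x: E\longrightarrow L^*/L^{*p}.
\]

\begin{lemm}\label{lm:versal}
  The $\Sigma$-systems over $L$ are exactly the homomorphisms $a_x$
  with $x\in (U/G)(L)$.
\end{lemm}
\begin{proof}
  By the definition of $G$, the obstruction to lifting an $A$-torsor $a$
  to a $G$-torsor is the collection of cup products
  $a(f)\cup a(1-f)\in H^2(L,\F_p)$. By the Merkurjev--Suslin theorem
  \cite{MS}, the cup product induces an isomorphism
  $K_2(L)/p\simeq H^2(L,\F_p)$. Thus $a$ lifts if and only if it is a
  $\Sigma$-system. The twist of $V$ by a $G$-torsor is a vector space
  over the infinite field $L$, so the twist of $U$ has an $L$-point.
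  Therefore every $G$-torsor is the fibre over a point of $(U/G)(L)$.
\end{proof}

Let $X$ be a smooth projective compactification of $U/G$ over $\Qb$
whose boundary $\bigcup D_j$ is a divisor with simple normal crossings.
The generic point of $X$ defines a $\Sigma$-system $F$ over $\Qb(X)$.
Consider the homomorphisms
\[
m_j: E\longrightarrow\F_p,\qquad m_j(e)=\ord_{D_j}F(e),
\]
and let $X'\subset X$ be the complement of those $D_j$ for which
$m_j\ne0$.

Let $x\in X(L)$. Denote by $J$ the set of indices $j$ with $x\in D_j$
and $m_j\neq0$, and choose local equations $y_j$ of these divisors. The
order of $F(e)$ along any other prime divisor through $x$ is divisible
by $p$. Since the local rings of $X$ are factorial, modulo $p$-th powers
we have
\begin{align}\label{local}
F(e)=u_e\prod_{j\in J}y_j^{m_j(e)},
\end{align}
where $u_e$ is a unit at $x$, unique up to the $p$-th power of a unit.

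\begin{lemm}\label{lm:boundary}
  For any $c_j\in L^*$, $j\in J$, the map
  \[
  e\longmapsto u_e(x)\prod_{j\in J}c_j^{m_j(e)}
  \]
  is a $\Sigma$-system over $L$.
\end{lemm}
\begin{proof}
  Complete the $y_j$ to a regular system of parameters $y_1,\dots,y_n$
  of $X_L$ at $x$, and put $c_i=1$ for $i\notin J$. The embedding of
  $L(X)$ into $L((y_1))\cdots((y_n))$ defines a valuation $w$ with
  residue field $L$ whose value group has the basis $w(y_i)$. Let
  $s: L(X)^*\to L^*$ be the homomorphism which sends each $w$-unit to
  its residue and $y_i$ to $c_i$. For $g\neq0,1$ there are the following
  possibilities:
  \begin{itemize}
  \item $w(g)>0$ or $w(1-g)>0$, and one of $s(g)$, $s(1-g)$ equals $1$;
  \item $w(g)<0$, and $s(1-g)=-s(g)$;
  \item $w(g)=w(1-g)=0$, and $s(1-g)=1-s(g)$.
  \end{itemize}
  In each case $\{s(g),s(1-g)\}=0$. Hence $s$ induces a map on $K_2$,
  and $s\circ F$ is a $\Sigma$-system.
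\end{proof}

In particular, the formula $a_x(e)=u_e(x)$ defines a $\Sigma$-system for
every $x\in X'(L)$. On $U/G$ it agrees with the previous definition.

\section{Logarithmic forms and $K_2(L)/p$}

For a ring $k$ of characteristic $p$ we write $\Omega^i_k$ for
$\Omega^i_{k/\F_p}$. We will use two standard facts about a field $k$.
The kernel of $d$ on $k$ is $k^p$. The Cartier operator on closed
$1$-forms sends $h^p\dlog u$ to $h\dlog u$.

Let $L$ be a field with a valuation $w$ whose value group is $\Q$ and
whose residue field $k$ has characteristic $p$. The residue of $u$ is
denoted by $\bar u$. Every $g\in L^*$ can be written as $uh^p$, where
$u$ is a unit, unique up to the $p$-th power of a unit. We obtain a
homomorphism
\[
\delta_w: L^*/L^{*p}\longrightarrow\Omega^1_k,\qquad
\delta_w(g)=\dlog\bar u.
\]

\begin{lemm}\label{lm:delta}
  If $a$ is a $\Sigma$-system over $L$, then $\psi=\delta_w\circ a$
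  satisfies
  \begin{align}\label{wedge}
  \psi(f)\wedge\psi(1-f)=0\quad\text{for all }f\in\Sigma.
  \end{align}
\end{lemm}
\begin{proof}
  Let $g\in L\setminus\{0,1\}$. If $w(g)>0$ or $w(1-g)>0$, then one of
  the forms $\delta_w(g)$, $\delta_w(1-g)$ is zero. If $w(g)<0$, then
  they are equal. In the remaining case both are multiples of
  $d\bar g$. Thus $\{g,h\}\mapsto\delta_w(g)\wedge\delta_w(h)$ is a
  well-defined homomorphism $K_2(L)/p\to\Omega^2_k$.
\end{proof}

Denote by $S_k$ the local ring $k[\tau]_{(\tau)}$. The module
$\Omega^1_{S_k}$ is free, and we have
$\Omega^1_k\subset\Omega^1_{S_k}\subset\Omega^1_{k(\tau)}$. Evaluation
at $\tau=0$ induces a map $\Omega^1_{S_k}\to\Omega^1_k$, which sends
$\dlog u$ to $\dlog u(0)$.

\begin{defn}
  Let $\omega: E\to\dlog k^*$ be a homomorphism. A deformation of
  $\omega$ is a homomorphism $\psi: E\to\dlog S_k^*$ which satisfies
  \eqref{wedge} and whose value at $\tau=0$ is $\omega$. We call
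  $\omega$ rigid over $k$ if every deformation $\psi$ is equal to
  $\omega$.
\end{defn}

The construction now consists of two steps.
\begin{itemize}
\item We show that if $\delta_v\circ a_x$ is rigid for some valuation
  $v$, then this homomorphism is constant on the $R$-equivalence class
  of $x$. This holds for any $\Sigma$.
\item For the function field of a non-uniruled variety we find $\Sigma$
  and $v$ such that the restriction of $\delta_v$ to $E$ is rigid.
  Automorphisms of $\C$ then produce uncountably many different rigid
  homomorphisms for the same group $G_\Sigma$.
\end{itemize}

\section{Rigid forms as invariants of $R$-equivalence}

In this section $L\supset\Qb$ is a field with a valuation $v$ as above,
$k$ is its residue field, and $\omega: E\to\dlog k^*$ is rigid over $k$.
For $g\in L(t)^*$ and $c\in L$ denote by $\ord_c g$ and $\lc_c g$ the
exponent and the coefficient of the lowest term in the Laurent expansion
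of $g$ in $t-c$.

\begin{lemm}\label{lm:path}
  Let $a$ be a $\Sigma$-system over $L(t)$. If the conditions
  \begin{align}\label{cond}
  \ord_c a(e)\equiv0\pmod p,\qquad \delta_v(\lc_c a(e))=\omega(e)
  \qquad(e\in E)
  \end{align}
  hold for one $c\in L$, then they hold for every $c\in L$.
\end{lemm}
\begin{proof}
  For $c\in L$ and $r\in\Q$ consider the Gauss valuation of $L(t)$ given
  by
  \[
  v_{c,r}\Bigl(\sum b_i(t-c)^i\Bigr)=\min_i\,(v(b_i)+ir).
  \]
  Its value group is $\Q$. Its residue field is $k(\tau)$, where $\tau$
  is the residue of $(t-c)/\pi$ and $\pi\in L^{*p}$ is any element with
  $v(\pi)=r$. Put $\psi_{c,r}=\delta_{v_{c,r}}\circ a$.

  Fix $c$. Let $e$ run through a basis of $E$, and represent $a(e)$ by a
  quotient $g_e$ of two polynomials in $t-c$. After removing finitely
  many points from $\Q$ we are left with finitely many intervals, on
  each of which every one of these polynomials has a unique term of
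  least value, independent of $r$. For such an interval $I$, let
  $\alpha_{e,I}(t-c)^{n_{e,I}}$ be the quotient of these terms for
  $g_e$. Call $I$ good if
  \[
  p\mid n_{e,I}\quad\text{and}\quad\delta_v(\alpha_{e,I})=\omega(e)
  \quad\text{for all }e.
  \]
  The conditions \eqref{cond} say that the interval which is unbounded
  from above is good.

  Let $r\in\Q$, and let $I^+$ and $I^-$ be the intervals containing the
  numbers slightly larger and slightly smaller than $r$. They may
  coincide. Multiply $g_e$ by an element of $L^{*p}$ so that it becomes
  a unit for $v_{c,r}$, and let $\bar g_e\in k(\tau)^*$ be its residue.
  Among the terms of least value at $r$, the one of lowest degree
  dominates on $I^+$ and the one of highest degree dominates on $I^-$.
  Hence the leading terms of $\bar g_e$ at $\tau=0$ and at $\tau=\infty$
  are, respectively,
  \[
  \beta_e^+\tau^{n_{e,I^+}}\quad\text{and}\quad
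  \beta_e^-\tau^{n_{e,I^-}},\qquad\text{where}\quad
  \dlog\beta_e^\pm=\delta_v(\alpha_{e,I^\pm}).
  \]

  Suppose that $I^+$ is good. Then $\psi_{c,r}(e)$ is the logarithmic
  differential of the unit $\tau^{-n_{e,I^+}}\bar g_e$ of $S_k$, and its
  value at $\tau=0$ is $\omega(e)$. By Lemma~\ref{lm:delta},
  $\psi_{c,r}$ is a deformation of $\omega$, and so $\psi_{c,r}=\omega$.
  If $I^-$ is good, the same argument applies with $\tau^{-1}$ in place
  of $\tau$. Conversely, suppose that $\psi_{c,r}=\omega$, and write
  $\omega(e)=\dlog\beta_e$ with $\beta_e\in k^*$. Then
  $\bar g_e\in\beta_e\,k(\tau)^{*p}$, and both $I^+$ and $I^-$ are good.

  Since there are finitely many intervals, it follows that for any
  $r\in\Q$ the conditions \eqref{cond} are equivalent to
  $\psi_{c,r}=\omega$. It remains to note that $v_{c,r}=v_{c',r}$ for
  $c'\ne c$ and $r=v(c-c')$.
\end{proof}

\begin{coro}\label{cor:inv}
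  The set
  \[
  X_\omega=\{x\in X'(L)\mid \delta_v\circ a_x=\omega\}
  \]
  is a union of $R$-equivalence classes of $X(L)$.
\end{coro}
\begin{proof}
  Let $\varphi:\PP^1_L\to X_L$ be a morphism with
  $\varphi(0)\in X_\omega$, and put $x=\varphi(1)$. The generic point of
  $\PP^1_L$ is mapped to $X'$, so it defines a $\Sigma$-system $a$ over
  $L(t)$. It satisfies \eqref{cond} for $c=0$, and hence for $c=1$.

  We use the expression \eqref{local} at $x$. The functions
  $y_j\circ\varphi$, $j\in J$, are nonzero, and
  \[
  b(e):=\lc_1a(e)=u_e(x)\prod_{j\in J}c_j^{m_j(e)},\qquad
  c_j=\lc_1(y_j\circ\varphi).
  \]
  We know that $\delta_v\circ b=\omega$. Suppose that $J$ contains an
  index $j$. Apply Lemma~\ref{lm:boundary} over the field $L(t)$, with
  $tc_j$ in place of $c_j$. We find that $e\mapsto b(e)\,t^{m_j(e)}$ is
  a $\Sigma$-system over $L(t)$. It satisfies \eqref{cond} for $c=1$,
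  and hence for $c=0$. This means that $m_j=0$, a contradiction.
  Therefore $J$ is empty, $x\in X'(L)$ and $a_x=b$.
\end{proof}

\section{Function fields of non-uniruled varieties}

Let $Y$ be a smooth projective complex variety of dimension at least two
which is not uniruled, and let $K=\C(Y)$. Choose a finitely generated
subring $\Lambda\subset\C$ and a smooth projective model $\cY_\Lambda$
of $Y$ over $\Lambda$ with geometrically irreducible fibres. By Noether
normalization there are an integer $N_0\geq1$ and algebraically
independent elements $t_1,\dots,t_s\in\Lambda\otimes\Q$ such that every
element of $\Lambda$ is integral over $\Z[1/N_0][t_1,\dots,t_s]$. From
now on, $p$ is any prime not dividing $N_0$.

Complete the $t_i$ by a set $B$ to a transcendence basis of $\C$ over
$\Q$. The set $B$ has the cardinality of the continuum. Take the Gauss
extension of the $p$-adic valuation to $\Q(t_1,\dots,t_s,B)$, and extend
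it to a valuation $v$ of $\C$. The value group is $\Q$, the residue
field $\kappa$ is algebraically closed, and the valuation ring $\cO_\C$
is henselian and contains $\Lambda$.

Put $\cY=\cY_\Lambda\otimes\cO_\C$, and let $Y_\kappa$ be its special
fibre. The local ring $\cO$ of $\cY$ at the generic point of $Y_\kappa$
is a localization of an \'etale algebra over a Gauss valuation ring.
Hence it is a valuation ring of $K$ with value group $\Q$. We denote
this valuation also by $v$. Its residue field is $k_0=\kappa(Y_\kappa)$.

\begin{lemm}\label{lm:free}
  Let $k$ be a finitely generated separable extension of $k_0$, and let
  $\eta\in Y_\kappa(k)$ be the corresponding point. Every morphism
  $\varphi:\PP^1_k\to Y_\kappa$ over $\kappa$ with $\varphi(0)=\eta$ is
  constant.
\end{lemm}
\begin{proof}
  Write $k=\kappa(W)$, where $W$ is a variety with a smooth morphism
  $\eta: W\to Y_\kappa$. After shrinking $W$ we obtain a morphism
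  $W\times\PP^1\to Y_\kappa$ which equals $\eta$ on $W\times\{0\}$.
  Assume that $\varphi$ is not constant. Then $\varphi_w$ is not
  constant for a general $w\in W(\kappa)$. The tangent vectors to $W$ at
  $w$ give sections of $\varphi_w^*T_{Y_\kappa}$ which generate its
  fibre at $0$. Hence this bundle has no summand of negative degree,
  that is, $\varphi_w$ is free.

  In particular $H^1(\PP^1,\varphi_w^*T_{Y_\kappa})=0$, so the scheme of
  morphisms from $\PP^1$ to $\cY_\Lambda$ is smooth over $\Lambda$ at
  $\varphi_w$ \cite[II.1.7]{Kol2}. Since $\cO_\C$ is henselian,
  $\varphi_w$ lifts to $\cO_\C$. The generic fibre of the lift is a
  nonconstant free rational curve on $Y$. Then $Y$ is uniruled
  \cite[IV.1.9]{Kol2}, contrary to our assumption.
\end{proof}

We call $f\in\cO$ {\em admissible} if $d\bar f\neq0$ in
$\Omega^1_{k_0}$. In this case $f$ is a unit and $1-f$ is admissible. We
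call $f,g\in\cO$ {\em independent} if $d\bar f\wedge d\bar g\ne0$. In
this case $f$, $g$, $f/g$ and $(1-f)/(1-g)$ are admissible.

Let $a_1,\dots,a_n\in\cO$ be admissible elements such that $a_1$ and
$a_2$ are independent. Denote by $P$ the localization of
$\Z[T_1,\dots,T_n]$ at the kernel of the map $T_i\mapsto\bar a_i$. We
have a local homomorphism $P\to\cO$, $f\mapsto f(a)$, and we call
elements of $P$ admissible or independent if their images are. Let $\cC$
be the smallest subset of $P$ which contains all $T_i$ and is closed
under the two operations
\begin{align}\label{ops}
f\longmapsto 1-f,\qquad (f,g)\longmapsto f/g\quad
\text{for independent } f,g.
\end{align}
All elements of $\cC$ are admissible.

\begin{lemm}\label{lm:constr}
  Every admissible polynomial in $\Z[T_1,\dots,T_n]$ belongs to $\cC$.
\end{lemm}
\begin{proof}
  Let $f,g\in\cC$ be independent. The formulas
  \[
  1/f=(g/f)/g,\qquad fg=g/(1/f),\qquad f-g=f\,(1-g/f),
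  \]
  \[
  -g=(f-g)-f,\qquad f+g=f-(-g)
  \]
  show, one after another, that these elements lie in $\cC$, because
  each time the operation is applied to an independent pair. Every
  element of $\cC$ is independent of $T_1$ or of $T_2$, so $\cC=-\cC$.

  It follows that $\cC$ contains the elements
  \[
  z=T_1T_2^{pi}+T_1^{pj}T_2,\qquad i,j\geq1,
  \]
  whose differentials are
  $\bar a_2^{pi}\,d\bar a_1+\bar a_1^{pj}\,d\bar a_2$. These vectors are
  Zariski dense in a plane in $\Omega^1_{k_0}$. Thus we can find
  $z\in\cC$ whose differential avoids any given finite set of affine
  lines. This justifies all choices of $z$ below.

  Let $f,g\in\cC$ be such that $f+g$ is admissible. Choose $z\in\cC$ for
  which the pairs $(f,z)$, $(f+z,g)$ and $(f+g+z,z)$ are independent.
  Then $f+g=((f+z)+g)-z\in\cC$.

  Let $M$ be the additive group generated by $\cC$, and let
  $f=f_1+\dots+f_l\in M$ be admissible, with $f_i\in\cC$. Choose
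  $z\in\cC$ for which all the sums $z+f_1+\dots+f_i$ are admissible. By
  the previous paragraph, $z+f\in\cC$ and then $f\in\cC$.

  It remains to show that $M$ is a subring. We have $1=T_1+(1-T_1)\in M$.
  For $f,g\in\cC$ choose $z\in\cC$ such that the pairs $(f,z)$ and
  $(f,g+z)$ are independent. Then $g+z\in\cC$ and $fg=f(g+z)-fz\in M$.
\end{proof}

Suppose now that $\Sigma$ consists of admissible elements. Let $k$ be a
finitely generated separable extension of $k_0$. The map
$k\otimes\Omega^1_{k_0}\to\Omega^1_k$ is injective. Denote by $\omega_k$
the composition of $\delta_v: E\to\Omega^1_{k_0}$ with the map to
$\Omega^1_k$, so that $\omega_k(f)=\dlog\bar f$ for $f\in\Sigma$.

Let $\psi$ be a deformation of $\omega_k$ and let $f\in\Sigma$. The
forms $\psi(f)$ and $\psi(1-f)$ are proportional, and their values at
$\tau=0$ are nonzero. Hence
\begin{align}\label{lambda}
\psi(1-f)=\lambda_f\,\psi(f),\qquad\lambda_f\in S_k^*,\qquad
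\lambda_f(0)=\frac{\bar f}{\bar f-1}.
\end{align}
We put
\[
\iota(f)=\frac{\lambda_f}{\lambda_f-1}\in S_k^*.
\]
Then $\iota(f)(0)=\bar f$ and $\lambda_f=\iota(f)/(\iota(f)-1)$. Since
$\lambda_{1-f}=\lambda_f^{-1}$, we have $\iota(1-f)=1-\iota(f)$. The
next lemma uses the configuration which underlies the five-term relation
for the dilogarithm.

\begin{lemm}\label{lm:five}
  Let $f,g\in\Sigma$ be independent. Assume that $h=f/g$ and
  $h'=(1-f)/(1-g)$ belong to $\Sigma$. Then
  \[
  \iota(h)=\iota(f)/\iota(g)\quad\text{and}\quad
  \lambda_{h'}=\lambda_h/\lambda_f.
  \]
\end{lemm}
\begin{proof}
  We have $g(1-h)=-(1-g)(1-h')$, and $-1$ is a $p$-th power in $K$.
  Applying $\psi$ and using \eqref{lambda}, we obtain
  \[
  \psi(g)+\lambda_h\bigl(\psi(f)-\psi(g)\bigr)=
  \lambda_g\psi(g)+\lambda_{h'}\bigl(\lambda_f\psi(f)-\lambda_g\psi(g)\bigr).
  \]
  The forms $\psi(f)$ and $\psi(g)$ are linearly independent, because
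  their values at $\tau=0$ are. Therefore
  \[
  \lambda_h=\lambda_{h'}\lambda_f,\qquad
  1-\lambda_h=\lambda_g(1-\lambda_{h'}).
  \]
  Since $\bar f\ne\bar g$, we have $\lambda_f\neq\lambda_g$. Eliminating
  $\lambda_{h'}$ gives
  \[
  \lambda_h=\frac{\lambda_f(1-\lambda_g)}{\lambda_f-\lambda_g}
  =\frac{\iota(f)}{\iota(f)-\iota(g)},
  \]
  which is the first formula.
\end{proof}

Fix an affine open subset of $\cY_\Lambda$ whose base change
$\Spec\mathcal A\subset\cY$ meets $Y_\kappa$. Write
\[
\mathcal A=\cO_\C[\xi_1,\dots,\xi_l]/(Q_1,\dots,Q_m)\subset\cO,
\]
where the functions $\xi_i$ are defined over $\Lambda$. Since
$\dim Y\geq2$, we may assume that $\xi_1$ and $\xi_2$ are independent.
Fix also an element $b_0\in B$ and put $f_0=\xi_1+b_0$.

\begin{thm}\label{tm:rigid}
  There is a finite set $\Sigma$ of admissible elements, containing
  $f_0$ and stable under $f\mapsto1-f$, such that $\omega_k$ is rigid
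  over $k$ for every finitely generated separable extension $k$ of
  $k_0$.
\end{thm}
\begin{proof}
  For each coefficient $c$ of the polynomials $Q_j$ choose
  $c'\in\cO_\C$ such that
  \begin{align}\label{fermat}
  c^{p+1}+(c')^{p+1}=1.
  \end{align}
  Let $\mathcal A_0\subset\mathcal A$ be the subring generated by all
  these $c$ and $c'$, by the $\xi_i$, and by $f_0$. Put $a_1=\xi_1$,
  $a_2=\xi_2$, $a_3=f_0$. Adding $a_1$ to each of the other generators
  which is not admissible, we obtain admissible generators
  $a_1,\dots,a_n$ of $\mathcal A_0$. Let $H_1,\dots,H_q$ generate the
  kernel of $\Z[T_1,\dots,T_n]\to\mathcal A_0$.

  The polynomials $T_1+H_j$ are admissible, since their image is $a_1$.
  By Lemma~\ref{lm:constr}, there is a finite sequence in $\cC$ with the
  following properties:
  \begin{itemize}
  \item it begins with $T_1,\dots,T_n$, and each later term is obtained
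    from earlier terms by one of the operations \eqref{ops};
  \item it contains all $T_1+H_j$;
  \item for every $i$ it contains $T_i/T_{i'}$ for some $i'\in\{1,2\}$
    such that $T_i$ and $T_{i'}$ are independent.
  \end{itemize}
  For each division $f/g$ performed in the sequence, adjoin the element
  $(1-f)/(1-g)$. Let $\Sigma\subset\cO$ be the closure under
  $f\mapsto1-f$ of the set of images of all these elements.

  Let $\psi$ be a deformation of $\omega_k$. We first show that
  $\lambda_f\in k$ for all $f\in\Sigma$. Since $\iota(a_i)(0)=\bar a_i$,
  the substitution $T_i\mapsto\iota(a_i)$ defines a homomorphism
  $\theta: P\to S_k$. By Lemma~\ref{lm:five} and induction,
  \begin{align}\label{theta}
  \iota(f(a))=\theta(f)
  \end{align}
  for every term $f$ of the sequence. Taking $f=T_1+H_j$, we obtain
  $\theta(H_j)=0$. Thus $\theta$ induces a ring homomorphism
  $\theta_0:\mathcal A_0\to S_k$ whose value at $\tau=0$ is the residue
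  map.

  The equation \eqref{fermat} defines a smooth plane curve of positive
  genus in characteristic $p$. Its points over $k(\tau)$ are defined
  over $k$, so $\theta_0(c)=\bar c$ for each coefficient $c$. It follows
  that the elements $\theta_0(\xi_i)$ satisfy the equations
  $\bar Q_j=0$. They define a morphism $\PP^1_k\to Y_\kappa$ which sends
  $0$ to $\eta$. It is constant by Lemma~\ref{lm:free}. Hence
  $\theta_0$ maps all $c$, $c'$ and $\xi_i$ into $k$.

  To treat the remaining generator $f_0$ in the same way, we include
  $b_0$ among the elements $c$ at the beginning of the construction,
  together with an element $b_0'$ satisfying \eqref{fermat}. Then
  $\theta_0(b_0)$ and $\theta_0(b_0')$ lie in $k$, and so
  $\theta_0(\mathcal A_0)\subset k$. Therefore $\theta(P)\subset k$. By
  \eqref{theta} and the second formula of Lemma~\ref{lm:five}, we get
  $\lambda_f\in k$ for all $f\in\Sigma$.

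  Now $\lambda_f=\bar f/(\bar f-1)$. Both $\psi(f)$ and $\psi(1-f)$ are
  closed, so \eqref{lambda} implies that $d\bar f\wedge\psi(f)=0$. Thus
  \[
  \psi(f)=\mu_f\dlog\bar f,\qquad\mu_f\in k(\tau),\qquad\mu_{1-f}=\mu_f.
  \]
  If $f$ and $g$ are independent and $f,g,f/g\in\Sigma$, then the
  equality $\psi(f/g)=\psi(f)-\psi(g)$ gives $\mu_{f/g}=\mu_f=\mu_g$. By
  the third property of the sequence, all $\mu_{a_i}$ are equal to the
  same element $\mu$. By induction, $\mu_f=\mu$ for every $f\in\Sigma$,
  that is, $\psi=\mu\,\omega_k$.

  Since $\psi(a_1)$ and $\psi(a_2)$ are closed, we have
  $d\mu\wedge d\bar a_1=d\mu\wedge d\bar a_2=0$. Hence $d\mu=0$ and
  $\mu=\nu^p$ for some $\nu\in k(\tau)$. The Cartier operator fixes the
  logarithmic form $\psi(a_1)=\nu^p\dlog\bar a_1$, so $\nu=\nu^p$ and
  $\mu\in\F_p$. Evaluation at $\tau=0$ gives $\mu=1$.
\end{proof}

Fix such a set $\Sigma$, and let $G=G_\Sigma$, $U$ and $X$ be as in
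Section~2. By Lemma~\ref{lm:versal}, there is a point $x\in(U/G)(K)$ for
which $a_x$ is the inclusion of $E$. Let $C_0\subset\C$ be the algebraic
closure of the field of fractions of $\Lambda$.

\begin{lemm}
  For every $b\in B$ there is an automorphism $\sigma_b$ of $\C$ over
  $C_0$ which preserves $v$ and sends $b_0$ to $b$.
\end{lemm}
\begin{proof}
  The residues of the elements of $B$ are algebraically independent over
  the residue field of $C_0$. Hence the restriction of $v$ to $C_0(B)$
  is a Gauss valuation, and it is invariant under the permutations of
  $B$. Extend a permutation which sends $b_0$ to $b$ to an automorphism
  of $\C$ over $C_0$. All extensions of a valuation of $C_0(B)$ to its
  algebraic closure $\C$ are conjugate. So after composing with an
  automorphism over $C_0(B)$ we may assume that $v$ is preserved.
\end{proof}

The automorphism $\sigma_b$ acts on $\cY=\cY_\Lambda\otimes\cO_\C$.
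Hence it acts on $K$, preserving $v$, and induces an automorphism
$\bar\sigma_b$ of $k_0$. Since $U\to U/G$ is defined over $\Qb$, we
obtain points
\[
x_b=\sigma_b(x)\in(U/G)(K),\qquad a_{x_b}=\sigma_b\circ a_x.
\]

\begin{lemm}\label{lm:distinct}
  Let $L$ be an extension of $K$. Assume that $v$ extends to a valuation
  $w$ of $L$ with value group $\Q$ whose residue field $k$ is finitely
  generated and separable over $k_0$. Then the points $x_b$, $b\in B$,
  have distinct classes in $X(L)/R$.
\end{lemm}
\begin{proof}
  Put $\omega_b=\delta_w\circ a_{x_b}$. This is the homomorphism
  $\omega_k$ for the extension given by the composition of
  $\bar\sigma_b$ with the inclusion $k_0\subset k$. By
  Theorem~\ref{tm:rigid}, it is rigid over $k$. The forms
  \[
  \omega_b(f_0)=\frac{d\bar\xi_1}{\bar\xi_1+\bar b}
  \]
  are pairwise distinct, and we apply Corollary~\ref{cor:inv}.
\end{proof}

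The assumption of the lemma holds if $L/K$ is finite of degree prime to
$p$. Indeed, $[L:K]$ is the sum of the degrees of the extensions of
henselizations, so one of these degrees is prime to $p$. The
corresponding residue degree divides it, and the value group remains
$\Q$.

\begin{lemm}\label{lm:chow}
  All points $x_b$ have the same class in $\CH_0(X_K)$.
\end{lemm}
\begin{proof}
  Regard $x_b$ as a rational map from $Y$ to $X_\C$, and let $\Gamma_b$
  be the closure of its graph. The variety $Y\times X_\C$ is defined
  over the algebraically closed field $C_0$, and the $\Gamma_b$ are
  conjugate over $C_0$. Hence they lie in one component of the Hilbert
  scheme and are algebraically equivalent. The algebraically trivial
  classes form a divisible subgroup of the Chow group of $Y\times X_\C$
  \cite[Example 19.1.2]{Ful}. Restriction to the generic fibre over $Y$
  maps this subgroup to the group of classes of degree zero in
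  $\CH_0(X_K)$. The latter group has finite exponent, since $X$ is
  rationally connected \cite[Proposition 11]{CT2}. Therefore the image
  is zero.
\end{proof}

The group $G$ is not Abelian, since otherwise $X$ would be rational and
$X(K)/R$ would be a point. Lemmas~\ref{lm:distinct} and \ref{lm:chow}
now give the result announced in the introduction.

\begin{thm}[Main]\label{main}
  Let $K$ be the function field of a non-uniruled complex variety of
  dimension at least two. For all but finitely many primes $p$ there is
  a finite $p$-group $G$ of class two with the following property. For
  every faithful representation $V$ of $G$ and every smooth projective
  model $X$ of $V/G$, the set $X(K)/R$ has the cardinality of the
  continuum.

  More precisely, a suitable model $X$ has a continuum of $K$-points
  which are rationally equivalent to each other, and no two of which
  become $R$-equivalent over a finite extension of $K$ of degree prime
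  to $p$.
\end{thm}

\begin{coro}
  Over $\C(x,y)$ there is a homogeneous space of a connected reductive
  group, with finite stabilizer, whose smooth compactifications have
  uncountably many $R$-equivalence classes of rational points.
\end{coro}
\begin{proof}
  Let $K$ be the function field of an Abelian surface, and write it as a
  finite extension of $K_0=\C(x,y)$. Take $G$ as in the theorem and
  $U=\GL_N$. The Weil restriction of $X_K$ to $K_0$ is a smooth
  compactification of the Weil restriction of $(\GL_N/G)_K$, which is a
  homogeneous space of the required kind. Its $K_0$-points and its
  rational curves over $K_0$ are the $K$-points and the rational curves
  over $K$ of $X$. Hence the points $x_b$ remain inequivalent.
\end{proof}

\begin{thebibliography}{CGP}

\bibitem[AV]{AV} E. Ambrosi, D. Valloni, {\em Reduction modulo $p$ of the
    Noether problem}, arXiv:2302.04153.

\bibitem[BK]{BK} S. Bloch, K. Kato, {\em $p$-adic \'etale cohomology},
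  Publ. Math. IH\'ES {\bf 63} (1986), 107--152.

\bibitem[Bog]{Bog} F. Bogomolov, {\em The Brauer group of quotient spaces
    by linear group actions}, Math. USSR-Izv. {\bf 30} (1988), 455--485.

\bibitem[BT]{BT} F. Bogomolov, Yu. Tschinkel, {\em Milnor $K_2$ and field
    homomorphisms}, Surveys in Differential Geometry XIII, International
  Press, 2009, 223--244.

\bibitem[CT1]{CT1} J.-L. Colliot-Th\'el\`ene, {\em Rational connectedness
    and Galois covers of the projective line}, Ann. of Math. {\bf 151}
  (2000), 359--373.

\bibitem[CT2]{CT2} J.-L. Colliot-Th\'el\`ene, {\em Un th\'eor\`eme de
    finitude pour le groupe de Chow des z\'ero-cycles d'un groupe
    alg\'ebrique lin\'eaire sur un corps $p$-adique}, Invent. Math.
  {\bf 159} (2005), 589--606.

\bibitem[CT3]{CT3} J.-L. Colliot-Th\'el\`ene, {\em Vari\'et\'es presque
    rationnelles, leurs points rationnels et leurs
    d\'eg\'en\'erescences}, in: Arithmetic Geometry, Lecture Notes in
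  Math. {\bf 2009}, Springer, 2011, 1--44.

\bibitem[CGP]{CGP} J.-L. Colliot-Th\'el\`ene, P. Gille, R. Parimala,
  {\em Arithmetic of linear algebraic groups over two-dimensional
    geometric fields}, Duke Math. J. {\bf 121} (2004), 285--341.

\bibitem[CK]{CK} J.-L. Colliot-Th\'el\`ene, B. Kunyavski\u{\i},
  {\em Groupe de Picard et groupe de Brauer des compactifications lisses
    d'espaces homog\`enes}, J. Algebraic Geom. {\bf 15} (2006), 733--752.

\bibitem[CS]{CS} J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc, {\em La
    $R$-\'equivalence sur les tores}, Ann. Sci. \'Ecole Norm. Sup.
  {\bf 10} (1977), 175--229.

\bibitem[EV]{EV} B. Erol, D. Valloni, {\em Unramified differential forms
    and the Noether problem in positive characteristic},
  arXiv:2612.37591.

\bibitem[Ful]{Ful} W. Fulton, {\em Intersection Theory}, second edition,
  Springer, 1998.

\bibitem[Gil]{Gil} P. Gille, {\em $R$-\'equivalence sur les
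    $G$-rev\^etements sur les corps locaux non archim\'ediens}, J. Number
  Theory {\bf 91} (2001), 284--292.

\bibitem[Kol1]{Kol1} J. Koll\'ar, {\em Nonrational hypersurfaces},
  J. Amer. Math. Soc. {\bf 8} (1995), 241--249.

\bibitem[Kol2]{Kol2} J. Koll\'ar, {\em Rational Curves on Algebraic
    Varieties}, Springer, 1996.

\bibitem[Kol3]{Kol3} J. Koll\'ar, {\em Rationally connected varieties over
    local fields}, Ann. of Math. {\bf 150} (1999), 357--367.

\bibitem[Kol4]{Kol4} J. Koll\'ar, {\em Specialization of zero cycles},
  Publ. Res. Inst. Math. Sci. {\bf 40} (2004), 689--708.

\bibitem[MS]{MS} A. Merkurjev, A. Suslin, {\em $K$-cohomology of
    Severi--Brauer varieties and the norm residue homomorphism}, Math.
  USSR-Izv. {\bf 21} (1983), 307--340.

\bibitem[MB]{MB} L. Moret-Bailly, {\em $R$-\'equivalence simultan\'ee de
    torseurs: un compl\'ement \`a l'article de P. Gille}, J. Number
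  Theory {\bf 91} (2001), 293--296.

\bibitem[Sal]{Sal} D. Saltman, {\em Noether's problem over an
    algebraically closed field}, Invent. Math. {\bf 77} (1984), 71--84.

\bibitem[Top]{Top} A. Topaz, {\em Reconstructing function fields from
    rational quotients of mod-$\ell$ Milnor $K$-theory}, Math. Ann.
  {\bf 366} (2016), 337--385.

\end{thebibliography}

\end{document}
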